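\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jy}{\langle y\rangle}

\title[Cylindrical tangent flows of anisotropic MCF]{Uniqueness of cylindrical tangent flows for the anisotropic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove rigidity of Wulff cylinders, and uniqueness of tangent flows at cylindrical singularities, for the anisotropic mean curvature flow with Cahn-Hoffman velocity. At a type I singularity, one cylindrical tangent flow suffices. We assume a spectral condition on the cross-section, which holds for every smooth uniformly convex norm on $\R^3$. No monotonicity formula is used: a second order obstruction, computed from first order data, is combined with barriers to give a discrete inequality of {\L}ojasiewicz type.
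\end{abstract}
\maketitle

\section{Introduction}

Let $\Phi>0$ be smooth and positively $1$-homogeneous on $\R^{n+1}\setminus\{0\}$, with $D^2\Phi(\nu)$ positive definite on $\nu^\perp$. Its Wulff shape $W$ is the convex body with support function $\Phi$. A hypersurface $M=\partial K$ with outward normal $\nu$ carries the Cahn-Hoffman field $\xi=D\Phi(\nu)$, the anisotropic shape operator $S=d\xi$ and the anisotropic mean curvature $H=\tr S$. The anisotropic mean curvature flow \cite{BP, An} is motion with velocity $-H\xi$, that is,
\begin{equation}\label{eq:flow}
\langle\partial_tX,\nu\rangle=-\Phi(\nu)H.
\end{equation}
Each subspace $V\subset\R^{n+1}$ of dimension $n-k$, where $1\le k\le n-1$, is the axis of a \emph{Wulff cylinder} $\Gamma_V=\partial(\sqrt{2k}\,W+V)$, and $\sqrt{-t}\,\Gamma_V$ solves (\ref{eq:flow}).

When $W$ is a ball, cylinders are rigid by Colding-Ilmanen-Minicozzi \cite{CIM} and are unique as tangent flows by Colding-Minicozzi \cite{CM15}. Other proofs and extensions appear in \cite{CM19, Z20, Z21, Gh, BL}. These works rely on Huisken's monotonicity formula \cite{Hu}, which has no known analogue for (\ref{eq:flow}) unless $W$ is an ellipsoid. Our aim is to prove rigidity and uniqueness without it.

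Let $\mathbb S_V$ be the unit sphere of $V^\perp$, with round metric $g$, and let $h=\Phi|_{\mathbb S_V}$. The Hilbert-Brunn-Minkowski operator of the cross-section is
\[\Delta_Vu=(\nabla^2h+hg)^{ab}\,(h\nabla_a\nabla_bu+2\nabla_ah\nabla_bu),\]
where upper indices denote the inverse matrix. The two lowest eigenvalues of $-\Delta_V$ are $0$ and $k$. We call $V$ \emph{nondegenerate} if $2k$ is not an eigenvalue, and \emph{stable} if all the other eigenvalues exceed $2k$.

Every axis is stable when $\Phi$ is $C^2$-close to the Euclidean norm, for which the next eigenvalue is $2k+2$. Every axis is also stable when $k=1$ and $\Phi$ is even (Appendix \ref{sec:planar}). So for norms on $\R^3$ the spectral hypotheses below are automatic.

\begin{theorem}[Uniqueness of tangent flows]\label{thm:unique}
Let $M_t=\partial K_t$, $t\in[-1,0)$, be a smooth, properly embedded solution of (\ref{eq:flow}). Suppose that one tangent flow at $(0,0)$ is given by $\Gamma_V$ with multiplicity one, and that either:
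\begin{enumerate}
\item $V$ is nondegenerate, and every sequence of rescalings at $(0,0)$ subconverges to some multiplicity one Wulff cylinder with the same $k$; or
\item $V$ is stable, and the flow is of type I, that is, $\sup_t\sup_{M_t}\sqrt{-t}\,|A|<\infty$ for the Euclidean second fundamental form $A$.
\end{enumerate}
Then $\Gamma_V$ is the only tangent flow. Moreover, for each $R$ and all $t$ near $0$, the set $B_R\cap M_t/\sqrt{-t}$ lies within distance $C_R/|\log(-t)|$ of $\Gamma_V$.
\end{theorem}

Here convergence with multiplicity one means that the rescaled regions converge to the solid cylinder, smoothly on compact sets. We say that $K$ is \emph{$\delta$-close} to $\Gamma_V$ if, in $B_{1/\delta}$, it is the region inside a graph over $\Gamma_V$ of $C^2$ norm at most $\delta$ (see Section \ref{sec:coord}).

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $\cV$ be a compact set of nondegenerate axes. There exists $\delta_0>0$ with the following property. Suppose that $K_t$, $t\in(-\infty,0)$, solves (\ref{eq:flow}) and that each $K_t/\sqrt{-t}$ is $\delta_0$-close to some cylinder with axis in $\cV$. Then $\partial K_t=\sqrt{-t}\,\Gamma_V$ for a fixed $V$. In particular, a self-shrinker which is $\delta_0$-close to such a cylinder is a Wulff cylinder.
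\end{theorem}

\begin{theorem}[Effective uniqueness]\label{thm:effective}
Let $\cV$ be as above. There exist $\delta_0>0$ and $C$ with the following property. Suppose that $\delta\le\delta_0$, that $K_t$ solves (\ref{eq:flow}) on an interval $I\subset(-\infty,0)$, and that each $K_t/\sqrt{-t}$ is $\delta$-close to $\Gamma_{V(t)}$ with $V(t)\in\cV$. Then $|V(t)-V(t')|\le C\delta$ for all $t,t'\in I$.
\end{theorem}

No convexity, noncollapsing or area bound is assumed, and $\Phi$ need not be close to Euclidean. We know of no earlier uniqueness theorem for cylindrical tangent flows of (\ref{eq:flow}) beyond the ellipsoidal case. The closest results without a monotonicity formula are those of Lynch \cite{Ly} and Cogo-Lynch-Vi\v{c}\'anek Mart\'inez \cite{CLV}, which concern convex ancient solutions of isotropic flows. We do not know whether one cylindrical tangent flow suffices in the absence of a type I bound.

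As in the work of Zhu \cite{Z21}, we use that the non-integrable Jacobi fields of a cylinder are obstructed at second order. Zhu detected this obstruction by a first order calculation, using the normalised curvature $A/|\mathbf H|$ of Colding-Minicozzi \cite{CM19}. Here we use a family of cones on which $S/H$ has exactly the same eigenvalues as on the cylinder. They express the obstruction through the linearised operator alone, and show that it has a sign for every $\Phi$. The outcome is a Riccati equation for the quadratic Jacobi mode, and a trace of this mode plays the role of the Gaussian area.

Several other ingredients have precedents. The Riccati equation is the anisotropic form of one found for the semilinear heat equation in \cite{FK} and for mean curvature flow in \cite{GK, BL}. Polynomially weighted supremum norms go back to Bricmont-Kupiainen \cite{BK}. The combination of a blow-up argument with a non-concentration estimate follows Simon \cite{Si}, Sz\'ekelyhidi \cite{Sz} and Ghosh \cite{Gh}. Our non-concentration estimate comes from a single global barrier, so it needs no pseudolocality theorem.

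Section \ref{sec:prelim} fixes notation, and Section \ref{sec:var} computes the obstruction. The barrier estimates are in Section \ref{sec:barrier}. Section \ref{sec:loj} proves the {\L}ojasiewicz inequality and all of the theorems except Theorem \ref{thm:unique}(2), which is treated in Section \ref{sec:typeI}.

\section{Preliminaries}\label{sec:prelim}

We fix $k$ and dilate space by $(2k)^{-1/2}$. The velocity becomes $-\frac1{2k}H\xi$, and $\Gamma_V=\partial(W+V)$. Distances between subspaces are measured through the orthogonal projections $P_V$, and $\jx=(1+|x|^2)^{1/2}$.

Fix a compact set $\cV$ of nondegenerate axes. Nondegeneracy is an open condition, so $\cV$ has a compact neighbourhood $\cV'$ of nondegenerate axes. Constants $c,C>0$ may depend on $\Phi,\cV,\cV'$.

\subsection{The rescaled flow}

From now on $K_\tau$ denotes $e^{\tau/2}K_t$ at $t=-e^{-\tau}$, and $M_\tau=\partial K_\tau$. For a function $\phi$ with $\nabla\phi\ne0$, set
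\[F[\phi]=\tfrac1{2k}\Phi(\nabla\phi)\Div D\Phi(\nabla\phi),\qquad \cN[\phi]=\phi_\tau+\tfrac12x\cdot\nabla\phi-F[\phi]-\phi.\]
Thus $F[\phi]=\mathsf a^{ij}(\nabla\phi)\phi_{ij}$, where $\mathsf a=\frac1{2k}\Phi D^2\Phi$ is $0$-homogeneous, and so $|F[\phi]|\le C_F|D^2\phi|$. The regions $\{\phi\le0\}$ move by the rescaled flow exactly when $\cN[\phi]=0$ on $\{\phi=0\}$.

Let $K^+$ be the spacetime track of $K_\tau$, and let $K^-$ be the closure of its complement. Suppose that $(x_0,\tau_0)\in K^\pm$, where $\tau_0$ is not the initial time. Suppose also that $\phi$ is smooth, vanishes at $(x_0,\tau_0)$, and satisfies $\pm\phi\le0$ at nearby points of $K^\pm$ with $\tau\le\tau_0$. Comparing velocities and curvatures at $(x_0,\tau_0)$ gives
\begin{equation}\label{eq:touch}
\pm(\phi_\tau+\tfrac12x\cdot\nabla\phi)\ge-C_F|D^2\phi|,\qquad\text{and}\quad\pm\cN[\phi]\ge0\ \text{ if }\nabla\phi\ne0.
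\end{equation}

A \emph{weak flow} is any pair of closed sets $K^\pm$ which cover spacetime and have this property; compare \cite{Gi}. The usual perturbation of test functions shows that Kuratowski limits of weak flows are weak flows. Testing with a function of large time derivative shows that each point of $K^\pm$, after the initial time, is a limit of points of $K^\pm$ at earlier times.

\subsection{Cylindrical coordinates}\label{sec:coord}

Write $\xi(\theta)=D\Phi(\theta)$. Each $x\notin V$ has a unique expression
\[x=r\xi(\theta)+y,\qquad r>0,\quad\theta\in\mathbb S_V,\quad y\in V,\]
and $r=r_V(x)=\max_{\theta\in\mathbb S_V}\langle x,\theta\rangle/\Phi(\theta)$. The coordinates depend smoothly on $(V,x)$. We have $\nabla r=\theta/\Phi(\theta)$, hence $\Phi(\nabla r)=1$ and $D\Phi(\nabla r)=\partial_r$. The volume form is $r^k\,dr\,d\mu\,dy$, where $d\mu=h\det(\nabla^2h+hg)\,d\theta$. A bar denotes the $\mu$-average over $\mathbb S_V$.

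Put $v=v_V=\frac12(r^2-1)$. Then $F[v]=\frac12$ and $\cN[v]=0$ away from $V$.

We say that $K_\tau$ is $\delta$-close to $\Gamma_V$ if, in $B_{1/\delta}$, we have $K^\pm_\tau=\{\pm(v-w)\le0\}$ for a function $w(\theta,y)$ with $\|w\|_{C^2}\le\delta$. A weak flow is \emph{$\delta$-cylindrical} on a time interval if it is smooth in $B_{1/\delta}$ and each slice is $\delta$-close to some cylinder with axis in $\cV$.

The operator $\Delta_V$ is self-adjoint on $L^2(\mu)$, with Dirichlet form $\int h(\nabla^2h+hg)^{ab}u_au_b\,d\mu$. Set $\cA=\frac1{2k}\Delta_V$. We use the following theorem of Hilbert; see \cite[Section 5]{KM}.

\begin{proposition}[Hilbert]\label{prop:hilbert}
The kernel of $\cA$ consists of the constants. The least positive eigenvalue of $-\cA$ is $\frac12$, and its eigenspace consists of the functions $J_z=\langle z,\theta\rangle/\Phi(\theta)$, $z\in V^\perp$.
\end{proposition}

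Nondegeneracy says that $\cA+1$ is invertible.

\section{Variation analysis}\label{sec:var}

The graph $\{v=w\}$ of a function $w(\theta,y,\tau)$ moves by the rescaled flow exactly when
\begin{equation}\label{eq:graph}
w_\tau=w-\tfrac12y\cdot\nabla_yw+\cR[w],\qquad\cR[w]:=\big(\tfrac12-F[v-w]\big)\big|_{r^2=1+2w}.
\end{equation}
Here $\cR[w]$ is a smooth function of $V$, $\theta$ and the $2$-jet of $w$, with no explicit dependence on $y$. Indices $i,j$ will refer to derivatives in $y$.

\subsection{First variation}

\begin{lemma}\label{lem:first}
There is a positive definite matrix $B(\theta)$, smooth in $(V,\theta)$, such that for every $u(\theta,y)$,
\[F[v-\lambda u]=\tfrac12-\lambda(r^{-2}\cA u+B^{ij}u_{ij})+O(\lambda^2).\]
\end{lemma}
\begin{proof}
Let $\mathsf H=D^2\Phi(\nabla r)$. This is a nonnegative form on covectors, with kernel spanned by $dr$. Since $\partial_ru=0$, up to $O(\lambda^2)$ we have
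\[\Phi(\nabla v-\lambda\nabla u)=r,\qquad D\Phi(\nabla v-\lambda\nabla u)=\partial_r-\lambda r^{-1}\mathsf H\nabla u.\]
Hence $F[v-\lambda u]=\frac12-\frac\lambda{2k}\Div(\mathsf H\nabla u)+O(\lambda^2)$.

The covectors $d\theta^a$ lie in $V^\perp$. The form $\mathsf H$ maps $V^\perp$ to the tangent space of $\xi(\mathbb S_V)$, which is spanned by the coordinate fields $\partial_{\theta^a}$. Therefore $\mathsf H(d\theta^a,dy^i)=0$. The $\theta$-block of $\mathsf H$ is $r^{-2}h(\nabla^2h+hg)^{ab}$. The $y$-block $2kB^{ij}:=\mathsf H(dy^i,dy^j)$ is positive definite and depends only on $\theta$. Taking the divergence with respect to $r^k\,dr\,d\mu\,dy$ proves the lemma.
\end{proof}

Thus (\ref{eq:graph}) linearises to $u_\tau=Lu$, where
\[L=\cA+B^{ij}(\theta)\partial_i\partial_j-\tfrac12y\cdot\nabla_y+1.\]

\begin{remark}
The mobility $\Phi(\nu)$ in (\ref{eq:flow}) is the reason that the drift is the only term of $L$ with a single $y$-derivative. Another such term could couple the fields $J_U$ and $J_\Theta$ below at first order. We make no claim about other mobilities.
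\end{remark}

\subsection{Jacobi fields}

Let $\Theta:V\to V^\perp$ be linear and let $U$ be a symmetric bilinear form on $V$. Define
\[J_\Theta=\frac{\langle\Theta y,\theta\rangle}{\Phi(\theta)},\qquad J_U=U(y,y)+\psi_U(\theta),\qquad\text{where }(\cA+1)\psi_U=-2B^{ij}U_{ij}.\]
Then $LJ_\Theta=LJ_U=0$.

The fields $J_\Theta$ come from tilting the axis. Indeed, if $V_\lambda$ is the graph of $\lambda\Theta$, then $V_\lambda^\perp=\{\zeta-\lambda\Theta^T\zeta:\zeta\in V^\perp\}$. Differentiating the formula for $r$ gives $\partial_\lambda r_{V_\lambda}=-J_\Theta$ at $\lambda=0$.

Fix $\sigma\in(0,\frac14]$ smaller than the modulus of every nonzero number $1-\frac d2-\lambda$, where $d\in\{0,1,2\}$ and $\lambda$ is an eigenvalue of $-\cA$ for some $V\in\cV'$. This is possible by Proposition \ref{prop:hilbert} and nondegeneracy.

\begin{lemma}\label{lem:liouville}
Suppose that $u_\tau=Lu$ for all $\tau\in\R$, and that $|u|\le\Lambda(\tau)\jy^p$ for some $p\geq 0$. Assume that $\Lambda$ is continuous and that $\Lambda\le Ce^{\sigma|\tau|}$ for $\tau\le0$.
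\begin{enumerate}
\item If also $\Lambda\le Ce^{\sigma\tau}$ for $\tau\ge0$, then $u=J_U+J_\Theta$ for some $U,\Theta$.
\item If $V$ is stable, then for some $U,\Theta$, $\ell\in V$, $z\in V^\perp$ and $s\in\R$,
\begin{equation}\label{eq:ancient}
u=J_U+J_\Theta+e^{\tau/2}(\ell\cdot y+J_z)+se^\tau.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
The substitution $y\mapsto e^{-(\tau-\tau_0)/2}y$ removes the drift near any time $\tau_0$. So by interior estimates, each third $y$-derivative $u'$ of $u$ obeys a bound of the same form as $u$. It solves $u'_\tau=(L-\frac32)u'$.

For each $q\geq0$ the function $(L-1)\jy^q$ is bounded above. Hence $\Xi_q=\jy^q+C_q$ satisfies $(L-\frac32)\Xi_q\le-\frac38\Xi_q$ when $C_q$ is large. For $\tau_0<0$ and $\eta>0$, the maximum principle gives
\[|u'|\le e^{-3(\tau-\tau_0)/8}\big(Ce^{\sigma|\tau_0|}\Xi_p+\eta\,\Xi_{p+1}\big)\qquad\text{for }\tau\ge\tau_0.\]
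Letting $\eta\to0$ and then $\tau_0\to-\infty$ shows that $u'=0$.

So $u=u_0+u_1+u_2$, with $u_d$ a homogeneous polynomial of degree $d$ in $y$, and
\[\partial_\tau u_2=\cA u_2,\quad\partial_\tau u_1=(\cA+\tfrac12)u_1,\quad\partial_\tau u_0=(\cA+1)u_0+B^{ij}(u_2)_{ij}.\]
Expand in eigenfunctions of $\cA$. The bound for $\tau\le0$ excludes every mode with a negative exponent, so $u_2=U(y,y)$ with $U$ constant. Then $u_0-\psi_U$ solves the homogeneous equation.

In case (1) the positive exponents are excluded as well. In case (2) only the eigenvalues $0$ and $\frac12$ of $-\cA$ can occur. Proposition \ref{prop:hilbert} identifies the remaining modes in both cases.
\end{proof}

\subsection{The second order obstruction}

Let $\cQ[w]$ be the quadratic Taylor term of $\cR[w]$. Lemma \ref{lem:first} gives the linearisation of $\cR$ at every constant, so
\[\cQ[w]=-2w\,\cA w+Q^{ij}(\theta)w_iw_j+\cQ'[w].\]
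Each monomial of $\cQ'$ is a product of two derivatives of $w$, at least one of which is a $\theta$-derivative or a second derivative.

\begin{proposition}\label{prop:obstruction}
We have $\bar Q=-\bar B$. Consequently, $\cQ[J_U]$ is a polynomial of degree at most two in $y$, whose quadratic part has average $-4\bar B(Uy,Uy)$.
\end{proposition}
\begin{proof}
For small $\omega\in V$ and $x\notin V$, let
\[g_\omega(x)=\max\{\langle x,\zeta\rangle:\Phi(\zeta)=1,\ P_V\zeta=-\omega\}.\]
This is smooth in $(\omega,x)$, and $g_\omega=r\,c_\omega(\theta)-\omega\cdot y$ with $c_0=1$. At the maximiser $\zeta$ there are Lagrange multipliers $\varrho>0$ and $y'\in V$ such that
\[x=\varrho D\Phi(\zeta)+y',\qquad\nabla g_\omega=\zeta,\qquad\partial_\omega g_\omega=-y'.\]
Pairing the first equation with $\zeta$ gives $\varrho=g_\omega-\omega\cdot\partial_\omega g_\omega$.

When $\omega=0$ and $x=\xi(\theta)$, we have $y'=0$. So $c_\omega=1-\gamma+O(|\omega|^3)$, where $\gamma=\gamma(\theta,\omega)$ is quadratic in $\omega$. It follows that $\varrho=r(1+\gamma+O(|\omega|^3))$.

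The cone $\{g_\omega=1\}$ is parametrised by $(\zeta,y')\mapsto y'+(1+\omega\cdot y')D\Phi(\zeta)$, and its Cahn-Hoffman field is $D\Phi(\zeta)$. Thus $S$ equals $1/\varrho$ in the $k$ directions of $\zeta$, and vanishes in the directions of $y'$. So $S/H$ has the same eigenvalues as on the cylinder, and $H=k/\varrho$ exactly.

Near $y=0$, the cone is the graph of
\[w^\omega=\tfrac12\big(c_\omega^{-2}(1+\omega\cdot y)^2-1\big)=\omega\cdot y+\tfrac12(\omega\cdot y)^2+\gamma+O(|\omega|^3).\]
On it $\nabla(v-w^\omega)=rc_\omega^{-1}\zeta$, and therefore
\[F[v-w^\omega]=\frac{r}{2c_\omega\varrho}=\frac12+O(|\omega|^3).\]
So the terms of $\cR[w^\omega]$ that are quadratic in $\omega$ must cancel:
\[B(\omega,\omega)+\cA\gamma+Q(\omega,\omega)=0.\]
Averaging gives $\bar Q=-\bar B$.

Finally, the $\theta$-derivatives and second derivatives of $J_U$ do not depend on $y$. So $\cQ'[J_U]$ has degree at most one, and the quadratic part of $\cQ[J_U]$ is $-2U(y,y)\cA\psi_U+4Q(Uy,Uy)$. The first term has average zero.
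\end{proof}

\subsection{Model solutions}

There are $\Theta(V,U)$ and $w_2(V,U)$, quadratic in $U$ and smooth in $V$, such that $w_2$ is a polynomial of degree at most two in $y$ and
\begin{equation}\label{eq:w2}
Lw_2+\cQ[J_U]=J_\Theta+J_{-4U\bar BU}.
\end{equation}
To see this, solve one degree at a time, taking $w_2$ orthogonal to the kernel in each degree. In degree two the operator is $\cA$, and the solvability condition is Proposition \ref{prop:obstruction}. In degree one the operator is $\cA+\frac12$, and the solvability condition determines $\Theta$. In degree zero the operator $\cA+1$ is invertible.

Fix a smooth nondecreasing function $\chi$ with $\chi(s)=s$ for $s\ge-\frac38$ and $\chi$ constant for $s\le-\frac7{16}$. Fix also a cutoff $\beta$ supported in $(-\frac7{16},\frac7{16})$, with $\beta=1$ on $[-\frac38,\frac38]$. We use two families of models, each with $V\in\cV'$.

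A \emph{quadratic model} is a pair $Z=(V,U)$ with $|U|\le1$. We set
\[f_Z=\chi(v_V)-\beta(v_V)(J_U+w_2),\]
and let $Z$ evolve by
\begin{equation}\label{eq:ode}
\dot V=\Theta(V,U),\qquad\dot U=-4U\bar BU.
\end{equation}
Here $\dot U$ is the covariant derivative given by orthogonal projection. The vector field (\ref{eq:ode}) is $O(|U|^2)$, and its derivative is $O(|U|)$.

A \emph{cylindrical model} is a triple $Z=(V,z,s)$ with $z\in V^\perp$ and $|z|,|s|\le\frac1{100}$. We set
\[f_Z=\chi(v_V(x-z)-s),\]
and let $Z$ evolve as $(V,e^{\tau/2}z,e^\tau s)$. These models describe shrinking cylinders translated in space and time. For them we put $U=0$.

Each family sits in a Euclidean space, and $\varphi_\tau$ denotes its flow. The model $(V,0)$, with $f=\chi(v_V)$, belongs to both. A tangent vector $\dot Z$ at $(V,0)$ determines a solution of $u_\tau=Lu$, namely
\[J_{\dot Z}=J_\Theta+J_U\qquad\text{or}\qquad J_{\dot Z}=J_\Theta+e^{\tau/2}J_z+se^\tau.\]
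On $\Gamma_V$, the derivative of $Z\mapsto f_{\varphi_\tau Z}$ in the direction $\dot Z$ is $-J_{\dot Z}(\tau)$.

\begin{lemma}\label{lem:model}
The functions $f_Z$ are smooth on $\R^{n+1}$, and $f=f_{Z(\tau)}$ has the following properties along any trajectory.
\begin{enumerate}
\item $|f_Z|\le C\jx^2$ and $|f_Z-f_{Z'}|\le C|Z-Z'|\jx^3$.
\item $|f_\tau|+|x\cdot\nabla f|+|D^2f|\le C(1+|f|+|U|\jx^3)$.
\item Where $|f|\le\frac14$ and $|U|\jx^2\le c$, we have $|\nabla f|\ge c$, $|D^2f|\le C$ and
\[|\cN[f]|\le C\jx^6(|U|^3+|U||f|).\]
\end{enumerate}
\end{lemma}
\begin{proof}
On the support of $\beta(v)$, the coordinates have bounded $x$-derivatives, and a derivative in $V$ costs one factor of $\jx$. Also $D^2v$ is bounded and $x\cdot\nabla v=2v+1$. This gives (1), (2) and the first two bounds in (3). For cylindrical models, $\cN[f]=0$ in the region of (3).

For quadratic models, in that region $f=v-w$ with $w=J_U+w_2$. So
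\[\cN[f]=f_\tau+\tfrac12-F[v-w]+w-\tfrac12y\cdot\nabla_yw,\]
where $f_\tau=-rJ_\Theta-J_{\dot U}+O(|U|^3\jx^3)$. On $\{f=0\}$, Taylor expansion and (\ref{eq:w2}) give $\cN[f]=O(|U|^3\jx^6)$. Since $F[v]\equiv\frac12$, the $r$-derivative of $\cN[f]$ is $O(|U|\jx^3)$. As $\partial_rf=r$, the estimate follows.
\end{proof}

\section{Barrier estimates}\label{sec:barrier}

Let $\Psi=\jx^p$, where $p\ge36$ is chosen in the next lemma. The \emph{excess} of a slice with respect to a model is
\[E(K_\tau,Z)=\inf\{\epsilon\ge0:\ \pm f_Z\le\epsilon\Psi\text{ on }K_\tau^\pm\}.\]
By Lemma \ref{lem:model}(1), it is finite and Lipschitz in $Z$, and the inequality $|f_Z|<\epsilon\Psi$ is automatic for large $|x|$. If $K_\tau$ is $\delta$-close to $\Gamma_V$, then $E(K_\tau,(V,0))\le C\delta$.

\subsection{The barrier}

\begin{lemma}\label{lem:barrier}
There exist $p,\epsilon_1,R_1,C_1$ with the following properties. Let $K$ be a weak flow on $[\tau_1,\tau_2]$ and let $Z(\tau)$ be a trajectory of models. Let $\epsilon(\tau)>0$ be smooth, with $|U(\tau)|^3\le\epsilon(\tau)\le\epsilon_1$. Suppose that
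\begin{equation}\label{eq:trap}
\pm f_{Z(\tau)}<\epsilon(\tau)\Psi\quad\text{on }K_\tau^\pm
\end{equation}
at time $\tau_1$. Then (\ref{eq:trap}) holds at all times, provided that either:
\begin{enumerate}
\item $\dot\epsilon\ge C_1\epsilon$; or
\item $\dot\epsilon\ge-\epsilon$, and (\ref{eq:trap}) holds in $\bar B_{R_1}$ at all times.
\end{enumerate}
Moreover, for $0<\alpha\le\epsilon_1$ and $R\ge R_1$, weak flows preserve the inequality
\begin{equation}\label{eq:thin}
\chi(v_V)<\alpha\big(R^{-p-1}\jx^{p+1}-1\big)\quad\text{on }K^+_\tau.
\end{equation}
\end{lemma}
\begin{proof}
If (\ref{eq:trap}) fails, then there is a first point of equality. We assume that it lies in $K^+$, the other case being symmetric, and we apply (\ref{eq:touch}) to $\phi=f-\epsilon\Psi$. Since $p\ge36$,
\begin{equation}\label{eq:Usmall}
|U|\jx^6\le\epsilon^{\frac13-\frac6p}(\epsilon\Psi)^{\frac6p}\le\epsilon^{\frac16}\max(1,\epsilon\Psi).
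\end{equation}

Suppose first that $\epsilon\Psi\ge\frac18$ at this point. If $\epsilon_1$ is small in terms of $p$, then $|x|$ is so large that $|D^2\Psi|\le\Psi$ and $x\cdot\nabla\Psi\ge\frac p2\Psi$. Lemma \ref{lem:model}(2), (\ref{eq:Usmall}) and $f=\epsilon\Psi$ give
\[\phi_\tau+\tfrac12x\cdot\nabla\phi+C_F|D^2\phi|\le(C-\tfrac p4)\epsilon\Psi-\dot\epsilon\Psi,\]
with $C$ independent of $p$. Fix $p\ge4C+8$. The right side is then negative, which contradicts (\ref{eq:touch}).

Suppose instead that $\epsilon\Psi\le\frac18$. By (\ref{eq:Usmall}), Lemma \ref{lem:model}(3) applies. Also
\[\epsilon(|\nabla\Psi|+|D^2\Psi|)\le C\epsilon\Psi/\jx\le C\epsilon^{1/p}.\]
So $\nabla\phi\ne0$ and $|F[\phi]-F[f]|\le C\epsilon\Psi/\jx$. Therefore
\[\cN[\phi]\le-\dot\epsilon\Psi+\epsilon\Psi\Big(1-\frac p2\frac{|x|^2}{\jx^2}+\frac C\jx+C\epsilon^{1/6}\Big).\]
For suitable $C_1$ and $R_1$, the bracket is less than $C_1$ everywhere and less than $-1$ outside $\bar B_{R_1}$. In both cases (1) and (2), this contradicts (\ref{eq:touch}).

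For (\ref{eq:thin}), repeat the argument with $f=\chi(v)+\alpha$, the weight $\jx^{p+1}$ and the constant $\epsilon=\alpha R^{-p-1}$. The first case is unchanged. In the second, $\cN[f]=-\alpha$ and the bracket is negative outside a fixed ball. So $\cN[\phi]\le-\alpha+C\epsilon$, which is negative once $R_1$ is large.
\end{proof}

In particular, for $\tau'\geq0$ we have
\begin{equation}\label{eq:growth}
E(K_{\tau+\tau'},\varphi_{\tau'}Z)\le Ce^{C_1\tau'}\max\{E(K_\tau,Z),|U|^3\},
\end{equation}
as long as the right side stays small and $\varphi_{\tau'}Z$ remains a model.

\subsection{Comparison of models}

\begin{lemma}\label{lem:distance}
There exist $\delta_1>0$ and $C$ with the following property. Let $K_\tau$ be $\delta_1$-close to a cylinder with axis in $\cV$. Let $Z,Z'$ be models of the same family, such that $|U|$, $|U'|$ and both excesses are at most $\delta_1$. Then
\[|Z-Z'|\le C\big(E(K_\tau,Z)+E(K_\tau,Z')\big).\]
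\end{lemma}
\begin{proof}
Otherwise there are counterexamples with $\delta_1\to0$ and $C\to\infty$, whose slices converge to some $\Gamma_V$. Any limit of $Z_i$ or $Z_i'$ describes a cylinder containing $\Gamma_V$, so it equals $(V,0)$.

After passing to a subsequence, $(Z_i'-Z_i)/|Z_i'-Z_i|$ converges to a unit tangent vector $\dot Z$. On compact parts of the $i$-th hypersurface, both $f_{Z_i}$ and $f_{Z_i'}$ are $o(|Z_i'-Z_i|)$. Hence $J_{\dot Z}(0)\equiv0$, which forces $\dot Z=0$.
\end{proof}

\subsection{Linearisation}

The next lemma shows that the excess cannot concentrate at infinity.

\begin{lemma}\label{lem:lin}
Let $K^i$ be weak flows which are $o(1)$-cylindrical on every compact interval of $\R$. Let $Z_i(\tau)$ be trajectories with $Z_i(0)\to(V,0)$, and let $\epsilon_i\to0$ be positive, with $|U_i(0)|^3=o(\epsilon_i)$. Suppose that, uniformly on compact intervals,
\[E(K^i_\tau,Z_i(\tau))\le(\Lambda(\tau)+o(1))\epsilon_i,\]
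where $\Lambda$ is continuous and $\Lambda\le Ce^{\sigma|\tau|}$ for $\tau\le0$. Then, along a subsequence:
\begin{enumerate}
\item The functions $\epsilon_i^{-1}f_{Z_i(\tau)}|_{M^i_\tau}$ converge locally uniformly to a solution of $u_\tau=Lu$ on $\Gamma_V\times\R$, with $|u|\le\Lambda\Psi$.
\item For every $\tau_0$,
\[\limsup_i\ \epsilon_i^{-1}E(K^i_{\tau_0},Z_i(\tau_0))\le\sup_{\tau\le\tau_0}e^{\tau-\tau_0}\|u(\tau)\|_{L^\infty(B_{R_1+1})}.\]
\item If $Z_i(0)$ is replaced by a model $Z_i(0)+\epsilon_i\dot Z+o(\epsilon_i)$, then the hypotheses still hold, and $u$ is replaced by $u-J_{\dot Z}$.
\end{enumerate}
\end{lemma}
\begin{proof}
On compact sets, $M^i_\tau$ and $\{f_{Z_i(\tau)}=0\}$ are graphs over $\Gamma_V$ of functions $w_i$ and $\tilde w_i$, which tend to zero in $C^2$. The first solves (\ref{eq:graph}). By Lemma \ref{lem:model}(3), the second solves it up to an error $O(|U_i|^3)=o(\epsilon_i)$.

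Hence $u_i=(w_i-\tilde w_i)/\epsilon_i$ solves a linear parabolic equation whose source tends to zero and whose coefficients converge locally uniformly to those of $L$. On $M^i_\tau$ we have $f_{Z_i(\tau)}=(1+o(1))\epsilon_iu_i$, so $u_i$ is locally bounded. Part (1) follows from the Krylov-Safonov estimate and the stability of viscosity solutions.

For (2), let $m$ denote the supremum. Fix $\eta>0$ and $\tau_1<\tau_0$, and set
\[\epsilon(\tau)=\epsilon_i\big(m+\eta+\Lambda(\tau_1)e^{\tau_1-\tau_0}\big)e^{\tau_0-\tau}.\]
For large $i$, (\ref{eq:trap}) holds at time $\tau_1$. It also holds in $\bar B_{R_1}$ for all $\tau\in[\tau_1,\tau_0]$. Indeed, it holds on $M^i_\tau$ by (1), while $f_{Z_i(\tau)}$ increases with $r$ near $r=1$ and has the sign of $r-1$ elsewhere in that ball. Apply Lemma \ref{lem:barrier}(2), and then let $i\to\infty$, $\eta\to0$ and $\tau_1\to-\infty$.

For (3), the new parameter $U'$ satisfies $|U'|^3\le C(|U_i|^3+\epsilon_i^3)=o(\epsilon_i)$. The rest follows from Lemma \ref{lem:model}(1) and the formula for the derivative of $f_{\varphi_\tau Z}$.
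\end{proof}

\section{The {\L}ojasiewicz inequality}\label{sec:loj}

Let $K$ be $\delta$-cylindrical, with $\delta$ small. At each integer time $j$, choose a quadratic model $Z_j=(V_j,U_j)$ attaining
\[\cE_j=\min_Z\max\{E(K_j,Z),|U|^3\}.\]
Then $\cE_j\le C\delta$. If $K_j$ is $\delta$-close to $\Gamma_V$, then Lemma \ref{lem:distance} gives $|V_j-V|+|U_j|\le C\delta$. By (\ref{eq:growth}) and Lemma \ref{lem:distance},
\begin{equation}\label{eq:step}
\cE_{j+1}+|Z_{j+1}-\varphi_1Z_j|\le C\cE_j,\qquad\text{so}\qquad|Z_{j+1}-Z_j|\le C(|U_j|^2+\cE_j).
\end{equation}

Fix $\gamma>0$ such that $\gamma\sum_{l\in\mathbb Z}e^{-\sigma|l|}\le\frac12$.

\begin{proposition}\label{prop:improve}
There exist $\delta_0>0$, $T\in\mathbb N$ and $C$ such that, if $K$ is $\delta_0$-cylindrical on $[j-T,j+T]$, then
\[\cE_j\le C|U_j|^3+\gamma\sum_{|l|\le T}e^{-\sigma|l|}\cE_{j+l}.\]
\end{proposition}
\begin{proof}
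Otherwise there are flows $K^i$ for which the estimate fails at $j=0$, with $T=C=i$ and $\delta_0=1/i$. Let $\epsilon_i>0$ be the value of $\cE_0$ for $K^i$. Then $|U_0|^3<\epsilon_i/i$, and $\cE_l\le\gamma^{-1}e^{\sigma|l|}\epsilon_i$ for $|l|\le i$.

Let $Z_i(\tau)$ be the trajectory through the minimiser at time $0$. Near these models, $\varphi_{\pm1}$ has Lipschitz constant $1+o(1)$. Summing (\ref{eq:step}), we find that the minimiser at a fixed time $l$ lies within $Ce^{\sigma|l|}\epsilon_i$ of $Z_i(l)$ for large $i$. Together with (\ref{eq:growth}), this verifies the hypotheses of Lemma \ref{lem:lin} with $\Lambda=Ce^{\sigma|\tau|}$.

By Lemma \ref{lem:liouville}(1), the limit is $u=J_{\dot Z}$ for some tangent vector $\dot Z$ to the quadratic models. Lemma \ref{lem:lin}(3) and (2) then give models $Z_i'$ with $E(K^i_0,Z_i')+|U_i'|^3=o(\epsilon_i)$. This contradicts the definition of $\epsilon_i$.
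\end{proof}

Our substitute for the Gaussian area is $\cI(Z)=\tr(\bar B_VU)$. We write $\cI_j=\cI(Z_j)$.

\begin{theorem}[Discrete {\L}ojasiewicz inequality]\label{thm:loj}
There exist $\delta_0,c,C>0$ such that, if $K$ is $\delta_0$-cylindrical on $[j_1,j_2]$, then
\begin{equation}\label{eq:loj}
c\sum_{j_1\le j<j_2}(|U_j|^2+\cE_j)\le\cI_{j_1}-\cI_{j_2}+C\sum_{j\in\partial}\cE_j.
\end{equation}
Here $\partial$ is the set of $j\in[j_1,j_2]$ within distance $T$ of an endpoint.
\end{theorem}
\begin{proof}
Along (\ref{eq:ode}), we have $\dot\cI=-4\tr(\bar BU\bar BU)+O(|U|^3)$, and $\bar B$ is positive definite. Since $|U_j|^3\le\cE_j$, it follows from (\ref{eq:step}) that
\begin{equation}\label{eq:dI}
c|U_j|^2\le\cI_j-\cI_{j+1}+C\cE_j.
\end{equation}
Sum Proposition \ref{prop:improve} over $j\notin\partial$. By the choice of $\gamma$, half of the total can be absorbed, which leaves
\[\sum_{j_1\le j\le j_2}\cE_j\le C\delta_0\sum_{j_1\le j<j_2}|U_j|^2+2\sum_{j\in\partial}\cE_j.\]
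Now sum (\ref{eq:dI}) and take $\delta_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:effective}]
The right side of (\ref{eq:loj}) is at most $C\delta$. So (\ref{eq:step}) gives $\sum|V_{j+1}-V_j|\le C\delta$. For $\tau\in[j,j+1]$, the axis at time $\tau$ lies within $C\delta$ of $V_j$, by (\ref{eq:growth}) and Lemma \ref{lem:distance}. After a shift of $\tau$, we may assume that the earlier of the two given times is an integer, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By (\ref{eq:loj}), the series $\sum_{j\in\mathbb Z}(|U_j|^2+\cE_j)$ converges. So the right side of (\ref{eq:loj}) tends to zero as $j_1\to-\infty$ and $j_2\to\infty$. Hence every $U_j$ and $\cE_j$ vanishes. By (\ref{eq:step}) and (\ref{eq:growth}), there is a single $V$ with $E(K_\tau,(V,0))=0$ for all $\tau$. This means that $K_\tau=W+V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}(1)]
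Let $\cV$ be a small closed ball about $V$. By hypothesis, $K_\tau$ is $o(1)$-close to some cylinder as $\tau\to\infty$, and the axes tend to $V$ along a sequence of times. By (\ref{eq:growth}), an axis in $\cV$ moves by $o(1)$ in unit time. So by Theorem \ref{thm:effective} and induction, the axes never leave $\cV$ after a sufficiently late time in that sequence.

Thus (\ref{eq:loj}) applies for all large $j_1<j_2$, and $\Sigma_j:=\sum_{l\ge j}(|U_l|^2+\cE_l)$ is finite. Letting $j_2\to\infty$ gives
\[\Sigma_j\le C\Big(|U_j|+\sum_{l=j}^{j+T}\cE_l\Big)\le C(\Sigma_j-\Sigma_{j+T+1})^{1/2}.\]
Unless $\Sigma_{j+T+1}=0$, this implies $\Sigma_{j+T+1}^{-1}-\Sigma_j^{-1}\ge c$. Hence $\Sigma_j\le C/j$.

By (\ref{eq:step}), the sequence $Z_j$ converges, necessarily to $(V,0)$, and $|Z_j-(V,0)|\le C\Sigma_j$. With (\ref{eq:growth}), we obtain $E(K_\tau,(V,0))\le C/\tau$ for large $\tau$. This gives both uniqueness and the stated rate.
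\end{proof}

\section{Type I singularities}\label{sec:typeI}

We now assume hypothesis (2) of Theorem \ref{thm:unique}, and show that it implies (1). Write $V_0$ for the given axis. Take $\cV$ to be a small closed ball about $V_0$, so that $\cV'$ may be chosen to consist of stable axes.

The rescaled flow satisfies $|A|\le C_I$. Since (\ref{eq:flow}) is quasilinear, interior estimates bound all derivatives of $A$. In the normal parametrisation,
\begin{equation}\label{eq:param}
X_\tau=\tfrac12X+\mathsf a^{ij}(\nu)\nabla_i\nabla_jX,\qquad\text{so}\qquad|X_\tau-\tfrac12X|\le CC_I.
\end{equation}

\subsection{Two lemmas}

The first lemma is an analogue of the regularity criterion of Giga-Kohn \cite{GiK}.

\begin{lemma}\label{lem:flat}
There exist $q$ and $\eta_0>0$, depending on $C_I$, with the following property. If $|A|^2<\eta_0\jx^q$ on $M_{\tau_0}$, then $|A|^2\le Ce^{-(\tau-\tau_0)/4}\jx^q$ on $M_\tau$ for all $\tau\ge\tau_0$.
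\end{lemma}
\begin{proof}
Let $\square=\partial_\tau-\mathsf a^{ij}\nabla_i\nabla_j$. The Codazzi and Simons identities give $\square A=-\frac12A+A*\nabla A+A*A*A$, in an evolving orthonormal frame. After absorbing the gradient term,
\[\square|A|^2\le-|A|^2+C_2|A|^4.\]
By (\ref{eq:param}), we also have $\square\jx^q\ge\frac q4\jx^q-C_q$ for some $C_q>0$.

Take $q\ge8C_2C_I^2$ and set $\Xi=\jx^q+4C_q$. At a first point where $|A|^2=\eta_0e^{-(\tau-\tau_0)/4}\Xi$, these inequalities give
\[\tfrac12\Xi+\tfrac q4\jx^q\le C_2|A|^2\,\Xi.\]
If $\jx^q\ge4C_q$, then the right side is at most $2C_2C_I^2\jx^q$, which is impossible. Otherwise $|A|^2\le8C_q\eta_0$, which is impossible for small $\eta_0$.
\end{proof}

The second lemma says that a neck cannot be thin enough to pinch too early.

\begin{lemma}\label{lem:thin}
There exist $R_2\geq R_1$ and $\delta_2>0$, depending on $C_I$, with the following property. Consider a solution which satisfies $|A|\le C_I/\sqrt{-t}$ and is smooth up to and including $t=0$. If a slice of its rescaled flow is $\delta_2$-close to $\Gamma_V$, then that slice violates (\ref{eq:thin}) with $R=R_2$, for every $\alpha\in(0,\epsilon_1]$.
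\end{lemma}
\begin{proof}
By (\ref{eq:param}), there is $R'$ such that $|P_VX|$ increases along trajectories whenever $|P_VX|\ge R'$. Choose $R_2$ so that $\jx<R_2$ on the set $\Omega=\{|P_Vx|\le R',\ r\le2\}$. Suppose that (\ref{eq:thin}) holds at the given time. By Lemma \ref{lem:barrier}, at all later times
\begin{equation}\label{eq:inside}
K_\tau\cap\Omega\subset\{r<1\}.
\end{equation}

For $\delta_2$ small, the given slice contains an $(n-k)$-disc $\{\theta=\theta_0,\ |y|\le R''\}$, where $R''$ is a large constant. On its boundary $|P_Vx|>R'$, and $P_V$ has degree one about $0$. Both properties persist as the disc moves with the flow. So at each later time the disc contains a point $x_\tau$ with $P_Vx_\tau=0$. The trajectory leading to $x_\tau$ stays in $\{|P_Vx|<R'\}$, and by (\ref{eq:inside}) it cannot cross $\{r=2\}$. Hence $x_\tau\in\Omega$.

Since the solution is smooth at $t=0$, the hypersurfaces $M_\tau$ subconverge near $x_\tau$ to a hyperplane. This hyperplane contains a line parallel to $V^\perp$ through the limit of the points $x_\tau$. That contradicts (\ref{eq:inside}).
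\end{proof}

\subsection{The ancient limit}

Let $d(\tau)=\min_{V\in\cV'}E(K_\tau,(V,0))$, which is continuous in $\tau$. Fix $\delta\le\delta_0$, small compared with the radius of $\cV$. We will use the following observation.

\begin{itemize}
\item[($*$)] For each $\delta'>0$ there is $\eta>0$ such that, if $K_\tau$ is $\delta$-close to a cylinder and $d(\tau)\le\eta$, then $K_\tau$ is $\delta'$-close to a cylinder.
\end{itemize}
Indeed, by interpolation with the derivative bounds, $M_\tau$ is a union of $C^2$-small graphs over a large part of the optimal cylinder. There is only one sheet, because this is so near the origin.

Let $\tau_i\to\infty$ be times at which $M_{\tau_i}\to\Gamma_{V_0}$. Suppose that $d(\tau)\not\to0$. Take $\eta$ as in ($*$) for $\delta'=\delta/2$, decreasing it so that $\eta<\limsup d$. Let $\tau_i'$ be the first time after $\tau_i$ with $d(\tau_i')=\eta$.

By the derivative bounds, a slice which is $\delta/2$-close to a cylinder stays $\delta$-close for a definite time. So ($*$), Theorem \ref{thm:effective} and induction show that $K$ is $\delta$-cylindrical on $[\tau_i,\tau_i']$, with axes within $C\delta$ of $V_0$. By (\ref{eq:growth}), $\tau_i'-\tau_i\to\infty$.

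Therefore the flows $K_{\tau_i'+\tau}$, which we call the \emph{approximating flows}, subconverge to a weak flow $\bar K$ that is $\delta$-cylindrical for $\tau\le0$. By (\ref{eq:loj}) and (\ref{eq:step}), there is $V\in\cV$ with $E(\bar K_\tau,(V,0))\to0$ as $\tau\to-\infty$. By ($*$), applied to the approximating flows, $\bar K_\tau$ is $o(1)$-close to $\Gamma_V$ as $\tau\to-\infty$.

\begin{proposition}\label{prop:ancient}
There are a time $\tau<0$ and a cylindrical model $Y$ such that $E(\bar K_\tau,Y)=0$.
\end{proposition}
\begin{proof}
Let $D(\tau)$ be the least excess of $\bar K_\tau$ among cylindrical models with $s=0$, and let $D^*(\tau)=\sup_{\tau'\le\tau}D(\tau')$. We may assume that $D^*>0$.

\emph{Step 1: linearisation.} Take any times $\sigma_i\to-\infty$ and put $\epsilon_i=D^*(\sigma_i)$. Let $(V_i,z_i,0)$ attain $D(\sigma_i)$. Let $K^i$ be the flow $\bar K_{\sigma_i+\tau}$, with the underlying solution translated in space so that $z_i=0$. Since $z_i\to0$, this changes excesses only by a factor $1+o(1)$ on intervals bounded above.

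As in (\ref{eq:step}), the minimisers at times one unit apart agree up to $C\epsilon_i$ after applying $\varphi_{-1}$, which is $1$-Lipschitz. So Lemma \ref{lem:lin} applies to the models $(V_i,0)$, with $\Lambda=C(1+|\tau|)$ for $\tau\le0$ and $\Lambda=Ce^{C_1\tau}$ for $\tau\ge0$. By stability, the limit $u$ has the form (\ref{eq:ancient}). Its coefficients are bounded by a constant independent of the sequence.

\emph{Step 2: we claim that $\tr(\bar BU)\le0$.} Apply (\ref{eq:loj}) to $K^i$ with $j_2=-N$, and let $j_1\to-\infty$. This gives
\[\cI_{-N}\le C\sum_{l=-N-T}^{-N}\cE_l.\]
Let $Z_i'$ be quadratic models with $Z_i'=(V_i,0)+\epsilon_i(\Theta,U)+o(\epsilon_i)$. By Lemma \ref{lem:lin}(3) and (2), their trajectories have excess at most $Ce^{-N/2}\epsilon_i$ at the times $l$ above, for large $i$. Hence $\cE_l\le Ce^{-N/2}\epsilon_i$. By Lemma \ref{lem:distance}, also
\[\cI_{-N}=\epsilon_i\big(\tr(\bar BU)+O(e^{-N/2})\big).\]
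Letting $N\to\infty$ proves the claim.

\emph{Step 3: we claim that $\Pi(y):=U(y,y)+\ell\cdot y+s$ is nonnegative on $V$.} Suppose that $\Pi(y_0)<0$. Let $\hat K^i$ be the rescaling of the solution underlying $K^i$ about the point $P_{V_i}y_0$ and the time $\epsilon_i\Pi(y_0)<0$. Lemma \ref{lem:lin} applies to $\hat K^i$, with limit
\[\hat u=u(\theta,y+e^{\tau/2}y_0,\tau)-\tfrac12\Pi(y_0)e^\tau.\]
For $\tau\ge0$, we have $\hat u=\frac12\Pi(y_0)e^\tau+O(e^{\tau/2}\jy^2)$. By Lemma \ref{lem:lin}(2), there is $C'$ such that $E(\hat K^i_\tau,(V_i,0))\le C'e^\tau\epsilon_i$ for each $\tau\ge0$ and all large $i$.

Put $\alpha=\frac14|\Pi(y_0)|e^\tau\epsilon_i$. The excess bound gives (\ref{eq:thin}) for $\hat K^i_\tau$, with axis $V_i$ and $R=R_2$, outside a ball whose radius is independent of $\tau$ and $i$. Inside that ball, (\ref{eq:thin}) follows from the expansion of $\hat u$, if we fix first $\tau$ and then $i$ large.

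The inequality is strict, and it is automatic for large $|x|$. So it also holds for the corresponding rescaling of a sufficiently late approximating flow, whose slice is moreover $\delta_2$-close to $\Gamma_{V_i}$. That rescaling is centred at a negative time. Its underlying solution is therefore smooth up to its own time zero, and satisfies the same type I bound. This contradicts Lemma \ref{lem:thin}.

\emph{Step 4: exponential decay.} Step 3 gives $U\ge0$, so $U=0$ by Step 2. Then $\ell=0$, by Step 3 again. We remove $J_\Theta+e^{\tau/2}J_z$ by Lemma \ref{lem:lin}(3), which leaves $u=se^\tau$. Lemma \ref{lem:lin}(2) now gives
\[\limsup_i\ D(\sigma_i-N)/D^*(\sigma_i)\le Ce^{-N}\]
along the subsequence, with $C$ independent of $N$ and of the sequence.

Fix $N$ with $Ce^{-N}<e^{-9N/10}$. Since the $\sigma_i$ were arbitrary, we have $D^*(\tau-N)\le e^{-9N/10}D^*(\tau)$ for all sufficiently negative $\tau$. Hence $D(\tau)\le Ce^{9\tau/10}$ as $\tau\to-\infty$.

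\emph{Step 5: conclusion.} Let $\tilde D\le D$ be the least excess among all cylindrical models, and suppose that $\tilde D$ never vanishes. By Step 4, we can choose new times $\sigma_i\to-\infty$ such that $\epsilon_i=\tilde D(\sigma_i)$ satisfies
\[\tilde D(\sigma_i+\tau)\le2e^{3\tau/4}\epsilon_i\qquad\text{for }\tau\le0.\]
As in Step 1, we linearise about the trajectory through the minimiser at time $\sigma_i$, and obtain a limit $u$ of the form (\ref{eq:ancient}).

Compare with the minimiser at time $\sigma_i+\tau$. This shows that $u(\tau)$ lies within $2e^{3\tau/4}\Psi$ of the span of the constants and the fields $J_\Theta,J_z$. Averaging over $\theta$ and letting $\tau\to-\infty$ gives $U=0$ and $\ell=0$.

Thus $u=J_{\dot Z}$ for a tangent vector $\dot Z$ to the cylindrical models. Lemma \ref{lem:lin}(3) and (2) then give $\tilde D(\sigma_i)=o(\epsilon_i)$, a contradiction.
\end{proof}

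\begin{proof}[Proof of Theorem \ref{thm:unique}(2)]
Suppose that $d(\tau)\not\to0$, and let $\tau$ and $Y$ be given by Proposition \ref{prop:ancient}. The model $Y$ describes a shrinking cylinder, which becomes extinct along an affine subspace at some time $t_1$. At time $\tau$, the excess of the approximating flows with respect to $Y$ tends to zero.

Apply (\ref{eq:growth}) after rescaling about the centre of this cylinder. It shows that the approximating solutions converge to the cylinder in the local Hausdorff sense, for later times $t<\min(t_1,0)$. By the derivative bounds, their curvatures converge as well. So the type I bound forces $t_1\ge0$.

If $Y$ has $z=0$ and $s=0$, then $d(\tau_i')\to0$ by (\ref{eq:growth}), which contradicts $d(\tau_i')=\eta$. Otherwise $(0,0)$ is not a singular point of the cylinder, so its rescaled curvature tends to zero on compact sets. The hypothesis of Lemma \ref{lem:flat} then holds at time $\tau_i'+N$, for $N$ and then $i$ large. Hence $|A|\to0$ on compact sets as $\tau\to\infty$. This contradicts the existence of a cylindrical tangent flow.

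Therefore $d(\tau)\to0$. The induction used to construct $\bar K$ now shows that $K$ is $\delta$-cylindrical for all large $\tau$. By ($*$) and the derivative bounds, hypothesis (1) holds, and the theorem follows from that case.
\end{proof}

\appendix

\section{Planar cross-sections}\label{sec:planar}

The next lemma is an infinitesimal form of the Bonnesen-type inequalities used in \cite{Ga, BLYZ}. We include a direct proof.

\begin{lemma}
If $k=1$ and $\Phi$ is even, then every axis is stable.
\end{lemma}
\begin{proof}
Here $h$ is $\pi$-periodic and $d\mu=h(h+h'')\,d\theta$. The eigenvalue equation is
\[(h^2u')'+\lambda h(h+h'')u=0.\]
The first three eigenvalues are $0,1,1$. By periodic Sturm-Liouville theory, an eigenfunction $u$ for the next eigenvalue $\lambda$ has exactly four zeros, all of them simple.

We may choose $u$ so that $u(\theta+\pi)=\pm u(\theta)$. The minus sign would give an odd number of zeros in each half period, so $u$ is $\pi$-periodic.

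Choose $\theta_0$ with $|u(\theta_0)|=\max|u|$, and set $\phi=h\,(u-u(\theta_0))$. This function vanishes at $\theta_0$ and $\theta_0+\pi$. Wirtinger's inequality on the two half circles, followed by an integration by parts, gives
\[0\le\int(\phi'^2-\phi^2)\,d\theta=\int h^2u'^2\,d\theta-\int(u-u(\theta_0))^2\,d\mu.\]
Since $u$ is nonconstant and has $\mu$-average zero,
\[\lambda\int u^2\,d\mu\ge\int u^2\,d\mu+u(\theta_0)^2\int d\mu>2\int u^2\,d\mu.\qedhere\]
\end{proof}

\end{document}
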